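\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\bb}{b^{(2)}}

\begin{document}

\title{An $\ell^2$ criterion for cubulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a torsion-free locally quasiconvex word-hyperbolic group acts properly and cocompactly on a CAT(0) cube complex if and only if it has cohomological dimension at most two and its second $\ell^2$-Betti number vanishes. No codimension-1 subgroup, hierarchy or finite quotient is assumed to exist. We deduce a boundary criterion for cubulation in which subgroups are replaced by functions of finite energy. In particular, every torsion-free word-hyperbolic group whose boundary has conformal dimension less than two is cubulated, and hence residually finite and linear.
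\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a word-hyperbolic group. We call $G$ \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex, and \emph{locally quasiconvex} if all its finitely generated subgroups are quasiconvex. Free groups and hyperbolic surface groups have both properties. So do the convex cocompact groups of isometries of $\mathbb H^3$ that have infinite covolume.

Actions on cube complexes are obtained from codimension-1 subgroups by Sageev's construction \cite{Sag95,Sag97}. Bergeron and Wise showed that the boundary detects when there are enough of them \cite{BW12}:

\begin{prop}\label{prop:BW}
If any two distinct points of $\partial G$ are separated by the limit set of a quasiconvex codimension-1 subgroup, then $G$ is cubulated.
\end{prop}

Call a group \emph{virtually special} if some finite index subgroup is the fundamental group of a compact special cube complex \cite{HW08}. For word-hyperbolic groups this is equivalent to being cubulated \cite{Ago13,Wis21}. Groves and Manning extended the theorems of Agol and Wise to improper actions \cite[Theorems A and D]{GM23}:

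\begin{prop}\label{prop:GM}
Let a word-hyperbolic group $G$ act cocompactly on a CAT(0) cube complex with quasiconvex hyperplane stabilizers. Then the stabilizers of cubes are quasiconvex. If they are all virtually special, then so is $G$.
\end{prop}

These results do not say where the subgroups are to come from. In applications they are supplied by an ambient geometry, a presentation, or a known hierarchy. One would like to recognize the cubulated groups by intrinsic invariants. Some hypothesis is needed, as there are word-hyperbolic groups with property (T), and a torsion-free one that is not residually finite has recently been constructed \cite{OAIa}.

In dimension two the natural invariant is the second $\ell^2$-Betti number $\bb_2$. Wise's conjectures on coherence and nonpositive immersions \cite{Wis20} lead to a two-dimensional virtual fibering problem: is a word-hyperbolic group with $\cd G\le 2$ and $\bb_2(G)=0$ virtually free-by-cyclic? Here the free kernel may have infinite rank. Kielak and Linton reduced this problem to cubulation \cite[Theorem 1.1]{KL24}:

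\begin{prop}\label{prop:KL}
A virtually special word-hyperbolic group $G$ with $\cd_\Q G\le 2$ is virtually free-by-cyclic if and only if $\bb_2(G)=0$.
\end{prop}

Our main result solves this problem for locally quasiconvex groups, and thereby determines which torsion-free locally quasiconvex groups are cubulated:

\begin{thm}\label{thm:main}
Let $G$ be a torsion-free locally quasiconvex word-hyperbolic group. The following are equivalent:
\begin{enumerate}
\item $\cd G\le 2$ and $\bb_2(G)=0$;
\item $G$ is cubulated;
\item $G$ is virtually free-by-cyclic.
\end{enumerate}
\end{thm}

The new implication is $(1)\Rightarrow(2)$. The implication $(2)\Rightarrow(3)$ is a recent theorem of Fisher, Linton and S\'anchez-Peralta \cite{FLS26}, and $(3)\Rightarrow(1)$ is standard.

As an application we obtain an analogue of Proposition~\ref{prop:BW} whose hypothesis mentions no subgroups. Let $\Gamma$ be a Cayley graph of $G$. A continuous function $f\colon G\cup\partial G\to\R$ has \emph{finite energy} if $\sum|f(x)-f(y)|^2<\infty$, where the sum is over the edges $xy$ of $\Gamma$.

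\begin{thm}\label{thm:boundary}
Let $G$ be a torsion-free word-hyperbolic group. Suppose that any two distinct points $u,v\in\partial G$ satisfy $f(u)\ne f(v)$ for some function $f$ of finite energy. Then $G$ is locally quasiconvex, cubulated, and virtually free-by-cyclic.
\end{thm}

The (Ahlfors regular) \emph{conformal dimension} of $\partial G$ is the infimum of the dimensions of the Ahlfors regular metrics that are quasisymmetric to a visual metric.

\begin{cor}\label{cor:confdim}
The conclusions of Theorem~\ref{thm:boundary} hold for every torsion-free word-hyperbolic group whose boundary has conformal dimension less than $2$.
\end{cor}

The closest earlier results to $(1)\Rightarrow(2)$ begin with a hierarchy. Linton proved that one-relator groups with negative immersions are virtually special \cite{Lin25}, and the preprint \cite{OAIb} treats all word-hyperbolic one-relator groups. These groups come with the Magnus hierarchy. Corollary~\ref{cor:confdim} was known for planar boundaries, where Ha\"issinsky showed that $G$ is virtually Kleinian \cite{Hai15}. Conformal dimension one was analyzed by Carrasco and Mackay \cite{CM22}.

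Here is the idea of the proof. Under hypothesis (1), every nontrivial finitely generated subgroup maps onto $\Z$ and therefore splits. The difficulty is that repeated splitting has no evident reason to stop. Suppose for simplicity that $G$ has a finite aspherical presentation. The vanishing of $\bb_2$ makes each $2$-cell of the Cayley complex the coboundary of an infinite $1$-cochain, which one may picture as half of a wall. This cochain is the expansion of a rational expression in elements of $G$. If $G$ is not virtually special, induction on the expression produces a subgroup which is still not virtually special, and on which the half wall runs along finitely many cosets of virtually special subgroups. We then cut along those cosets using Proposition~\ref{prop:GM}. What remains has cohomological dimension one and so is free, a contradiction.

The use of series expansions to pass from $\ell^2$-Betti numbers to subgroups is due to Kielak \cite{Kie20}, and has been used to lower the dimension of kernels in residually poly-$\Z$ groups; see \cite{FS26}. Those arguments start from a residual property, whereas here it is part of the conclusion.

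The cutting operations are described in \S\ref{sec:cut} and the series in \S\ref{sec:series}. Theorem~\ref{thm:main} is proved in \S\ref{sec:main}, and Theorem~\ref{thm:boundary} and Corollary~\ref{cor:confdim} in \S\ref{sec:boundary}.

\section{Cutting Bad Subgroups}\label{sec:cut}
Throughout this section $G$ is torsion-free, word-hyperbolic and locally quasiconvex. A finitely generated subgroup of $G$ is \emph{good} if it is virtually special, and \emph{bad} otherwise. Thus both words imply finite generation. We use the following facts.
\begin{enumerate}
\item[(a)] Finitely generated subgroups of $G$ are word-hyperbolic and locally quasiconvex. The intersection of two of them is finitely generated \cite{Sho91}.
\item[(b)] Finitely generated subgroups of good subgroups are good \cite[\S7]{HW08}. Goodness is preserved by conjugation and by passage to finite index overgroups.
\item[(c)] If $P\le G$ is finitely generated, there is a bound on the number of points of $G/P$ fixed by a nontrivial subgroup. This is the finite height of quasiconvex subgroups \cite{GMRS98}.
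\item[(d)] If a bad subgroup acts cocompactly on a CAT(0) cube complex with finitely generated hyperplane stabilizers, then some $0$-cube has bad stabilizer. This follows from Proposition~\ref{prop:GM} and (b), since the stabilizer of a cube virtually fixes its vertices.
\end{enumerate}

\begin{lem}\label{lem:kernel}
If $H$ is bad, then the kernel of any homomorphism $H\to\Z$ contains a bad subgroup.
\end{lem}
\begin{proof}
We may assume the homomorphism is nontrivial. As $H$ is finitely presented, it is an HNN extension whose base and associated subgroups are finitely generated and lie in the kernel \cite[Theorem A]{BS78}. Apply (d) to the Bass--Serre tree.
\end{proof}

We also need to handle homomorphisms that are defined only on a subgroup.

\begin{lem}\label{lem:partial}
Let $P\le G$ be finitely generated and let $\phi\colon P\to\Z$ be a homomorphism. Every bad subgroup $H$ contains a bad subgroup $H'$ such that, for each $g\in G$, the group $P\cap g^{-1}H'g$ is either good or contained in $\ker\phi$.
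\end{lem}
\begin{proof}
By (c) we can choose a bad subgroup $H_1\le H$ fixing as many points of $G/P$ as possible. Let these points be $g_1P,\dots,g_rP$, where possibly $r=0$. Applying Lemma~\ref{lem:kernel} $r$ times gives a bad subgroup $H'\le H_1$ on which all the homomorphisms $h\mapsto\phi(g_i^{-1}hg_i)$ vanish. If $gP=g_iP$ for some $i$, then $g^{-1}H'g\le\ker\phi$. Otherwise $H'\cap gPg^{-1}$ is finitely generated and fixes at least $r+1$ points of $G/P$, so it is good.
\end{proof}

The next result turns a cocycle into a system of walls. The relation between such cocycles and coarse separation goes back to Kropholler and Roller \cite{KR89}.

\begin{prop}\label{prop:cocycle}
Let $H$ be bad, let $\Omega$ be an $H$-set whose point stabilizers $H_\omega$ are good, and let $V=\bigoplus_{\omega\in\Omega}V_\omega$ be an $H$-module with $hV_\omega=V_{h\omega}$. Then each class in $H^1(H;V)$ restricts to zero on some bad subgroup of $H$.
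\end{prop}
\begin{proof}
Represent the class by $c\colon H\to V$ with $c(hx)=c(h)+hc(x)$, and write $c_\omega$ for the $V_\omega$-component of $c$. Since $H$ is finitely generated, we may discard all but finitely many orbits of $\Omega$. Let $X$ be a contractible Rips complex with vertex set $H$.

\emph{The walls.} For each simplex $\sigma$ of $X$, the set of $\omega$ for which $c_\omega$ is nonconstant on the vertices of $\sigma$ is finite, and it depends equivariantly on $\sigma$. Hence for each $\omega$, the simplices on which $c_\omega$ is nonconstant form finitely many $H_\omega$-orbits. As $H_\omega$ is finitely generated, they lie in a nonempty connected $H_\omega$-cocompact subcomplex $N_\omega$. We choose these so that $N_{h\omega}=hN_\omega$. Each compact subset of $X$ then meets $N_\omega$ for only finitely many $\omega$.

Extend $c_\omega$ to $X-N_\omega$ by assigning to each open simplex the common value at its vertices. The extension is locally constant and satisfies
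\begin{equation}\label{eq:equivariance}
c_{h\omega}(hx)=c_{h\omega}(h)+h\,c_\omega(x)\qquad(h\in H,\ x\in X-N_\omega).
\end{equation}

Our walls are the partitions $\{U,X-U\}$, where $U$ is a component of some $X-N_\omega$. The subcomplexes $\overline U$ and $X-U$ are connected and cover $X$. Since $H_1(X)=0$, their intersection, which is the frontier of $U$, is connected. The frontier is nonempty and lies in $N_\omega$, so a given $U$ arises from only finitely many $\omega$. As $X$ is locally finite, each vertex lies in the frontier of only finitely many $U$. It follows that two points are separated by finitely many walls, that there are finitely many orbits of walls, and that the stabilizer of $U$ acts cocompactly on its frontier. This stabilizer is therefore finitely generated, and hence quasiconvex.

Crossing walls have intersecting frontiers, because the frontiers and the halfspaces are connected. By quasiconvexity, there are only finitely many orbits of families of walls whose frontiers pairwise intersect. Thus $H$ acts cocompactly on the dual cube complex; see \cite{Sag97} and \cite[\S7]{HrW14}. By (d), some $0$-cube $v$ has a bad stabilizer $H'$.

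\emph{The fixed vector.} Recall that $v$ chooses one halfspace from each wall, that the chosen halfspaces pairwise intersect, and that all but finitely many of them contain the vertex $1$. For each $\omega$, at most one component of $X-N_\omega$ is chosen by $v$. For all but finitely many $\omega$, we have $1\notin N_\omega$ and $v$ chooses the component containing $1$.

So the set of $\omega$ for which no component is chosen is finite and $H'$-invariant. If it contained some $\omega$, then $H'$ would be virtually contained in $H_\omega$, and hence good. Thus $v$ chooses exactly one component $U_\omega$ of each $X-N_\omega$.

Let $w_\omega$ be the value of $c_\omega$ on $U_\omega$. For all but finitely many $\omega$ we have $w_\omega=c_\omega(1)=0$, so $w=(w_\omega)$ lies in $V$. If $h\in H'$ then $hU_\omega=U_{h\omega}$, and \eqref{eq:equivariance} gives $c(h)=w-hw$.
\end{proof}

\section{Rational Series}\label{sec:series}
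In this section $G$ is a countable \emph{locally indicable} group, meaning that each nontrivial finitely generated subgroup maps onto $\Z$. Jaikin-Zapirain and L\'opez-\'Alvarez proved the following \cite{JL20}:

\begin{prop}\label{prop:division}
The ring $\Q G$ embeds in a division ring $\D$, which it generates as a division ring, such that $\bb_k(G)=\dim_\D H_k(G;\D)$. Moreover $\D$ is Hughes-free.
\end{prop}

To explain the last assertion, let $\D_P$ denote the division subring generated by a subgroup $P$. Suppose $P$ is finitely generated, $\phi\colon P\to\Z$ has kernel $N$, and $\phi(t)=1$. Hughes-freeness says that the powers of $t$ are linearly independent over $\D_N$. So $\D_P$ is the Ore division ring of fractions of the skew polynomial ring $\D_N[t^{\pm1}]$, and it embeds in the skew Laurent series ring $\D_N((t))$. Each $a\in\D_P$ thus has an expansion $a=\sum_{j\ge j_0}a_j$, with \emph{components} $a_j\in\D_Nt^j$.

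Fix a Conradian left order on $G$ of maximal rank, that is, one whose convex jumps embed in $\Q$. Such orders exist \cite[\S2]{Gra20}. Each nontrivial finitely generated subgroup then has a nondecreasing epimorphism to $\Z$, obtained from the highest jump occupied by one of its generators.

Let $\M$ be the left $\Q G$-module of series $\sum q_gg$ with rational coefficients and well-ordered support. Gr\"ater proved \cite[\S8]{Gra20}:

\begin{prop}\label{prop:grater}
The action of $\Q G$ on $\M$ extends to an action of $\D$.
\end{prop}

For $a\in\D$ we write $\widehat a=a\cdot1\in\M$. The map $a\mapsto\widehat a$ is $\Q G$-linear and is the identity on $\Q G$. The following lemma describes the support of $\widehat a$. It is a form of the complexity induction of Hughes and Dubrovin, as developed in \cite{DHS04,JL20,Gra20}, and we prove the version that we need.

\begin{lem}\label{lem:levels}
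There is an ordinal-valued function $\kappa$ on $\D$ such that for each $a\in\D$, either $\supp\widehat a$ has at most one element, or there are a finitely generated subgroup $P$, a homomorphism $\phi\colon P\to\Z$ and an element $u\in G$ for which:
\begin{enumerate}
\item $\supp\widehat a\subset Pu$;
\item the restriction of $\widehat a$ to each \emph{level} $\phi^{-1}(j)u$ equals $\widehat{a_j}$ for some $a_j\in\D$ with $\kappa(a_j)<\kappa(a)$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Expressions.} We define three kinds of formal expressions recursively. A \emph{monomial} is a product $q\,g_0A_1g_1\cdots A_kg_k$, where $k\ge0$, $q\in\Q^\times$, $g_i\in G$ and the $A_i$ are atoms. A \emph{sum} is a finite, possibly empty, sum of monomials. An \emph{atom} is $s^{-1}$, where $s$ is a sum whose value in $\D$ is nonzero. The group elements appearing at any depth in an expression are its \emph{letters}. Every element of $\D$ is the value of a sum.

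Writing $\oplus$ for the natural sum of ordinals, define complexities by
\[
\kappa(q\,g_0A_1\cdots A_kg_k)=\bigoplus_i\omega^{\kappa(A_i)},\qquad
\kappa\Big(\sum_i m_i\Big)=\bigoplus_i\omega^{\kappa(m_i)},\qquad
\kappa(s^{-1})=\kappa(s).
\]
A natural sum decreases when a term $\omega^\alpha$ is replaced by finitely many terms $\omega^\beta$ with $\beta<\alpha$. Note also that the atoms in the monomials of $s$ have complexity at most $\kappa(s)$. For $a\in\D$, let $\kappa(a)$ be the least complexity of a sum with value $a$.

\emph{Homogeneity.} Let $\phi$ be a homomorphism to $\Z$ from a subgroup containing all the letters of an expression. Give each letter $g$ the degree $\phi(g)$. A monomial is \emph{homogeneous} if its atoms are, and its degree is then the sum of the degrees of its factors. A sum is homogeneous if its monomials are homogeneous of a common degree. An atom $s^{-1}$ is homogeneous if $s$ is, and has the opposite degree.

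Call an expression \emph{reduced} if every $\phi$ for which it is homogeneous vanishes on all its letters. This property is preserved when all letters are conjugated by one element. We claim that each nonempty sum $s$ has the same value as $s'u$, where $u\in G$ and $s'$ is a reduced sum with $\kappa(s')=\kappa(s)$.

By induction, each atom in a monomial of $s$ can be rewritten as a group element times a reduced atom of the same complexity. Moving group elements to the right by conjugating atoms, we rewrite the $i$th monomial as $m_i'u_i$, where $m_i'$ is a rational multiple of a product of reduced atoms. Put $u=u_1$ and $s'=\sum_i m_i'(u_iu_1^{-1})$. If $s'$ is homogeneous for $\phi$, then $\phi$ kills the letters of each $m_i'$. Comparing degrees with the first monomial gives $\phi(u_iu_1^{-1})=0$. This proves the claim.

\emph{Components.} Let $P$ be finitely generated, let $\phi\colon P\to\Z$ be onto, and consider expressions with letters in $P$. The value of a homogeneous expression of degree $j$ lies in $\D_Nt^j$. We show by induction on the construction that each component of the value of an inhomogeneous expression is:
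\begin{itemize}
\item for an atom $A$, a finite sum of monomials all of whose atoms have complexity less than $\kappa(A)$;
\item for a monomial $m$, a finite sum of monomials of complexity less than $\kappa(m)$;
\item for a sum $s$, the value of a sum of complexity less than $\kappa(s)$.
\end{itemize}
Let $A=s^{-1}$, and represent the components of $s$ by sums $s_j$ with $\kappa(s_j)<\kappa(s)$. Let $s_{j_0}$ be the first with nonzero value. By the geometric series, each component of $A$ is a finite sum of signed products of the atom $s_{j_0}^{-1}$ and the $s_j$. Multiplying out gives the first assertion. For a monomial, keep the homogeneous atoms, expand the others, and multiply out. For the $j$th component of a sum, keep the homogeneous monomials of degree $j$, delete the other homogeneous monomials, and replace each inhomogeneous one by its $j$th component. At least one monomial is deleted or replaced, so the complexity drops.

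\emph{Series.} Now let $a\ne0$. Write $a=a'u$, where $a'$ is the value of a reduced sum $s'$ with $\kappa(s')=\kappa(a)$. Let $P$ be generated by the letters of $s'$. If $P$ is trivial then $a\in\Q u$ and we are done. Otherwise, a nondecreasing epimorphism $u^{-1}Pu\to\Z$ provides an epimorphism $\phi\colon P\to\Z$ such that $pu\mapsto\phi(p)$ is nondecreasing on $Pu$. As $s'$ is reduced, it is inhomogeneous for $\phi$. So the components $a_j'$ of $a'$ give elements $a_j=a_j'u$ with $\kappa(a_j)<\kappa(a)$.

It remains to compare components with levels. The elements of $\D$ that commute with a given linear operator on $\M$ form a division subring. Hence, for any subgroup $Q$, restriction of series to a coset $Qx$ commutes with $\D_Q$. In particular, $\D_P$ preserves the space $\M'$ of series supported in $Pu$, and $\D_N$ acts on each level separately.

A subset of $Pu$ is well-ordered exactly when it meets each level in a well-ordered set and misses all sufficiently negative levels. So levelwise multiplication makes $\M'$ a module over $\D_N((t))$. The two resulting actions of $\D_P$ on $\M'$ agree on $\Q P$, and therefore on the division ring it generates. Thus $\widehat a=a'\cdot u$ lies in $\M'$, and its restriction to the $j$th level is $a_j'\cdot u=\widehat{a_j}$.
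\end{proof}

\section{Cubulating Locally Quasiconvex Groups}\label{sec:main}
Until the proof of Theorem~\ref{thm:main} below, $G$ is a locally quasiconvex word-hyperbolic group with $\cd G\le2$ and $\bb_2(G)=0$. Chains have rational coefficients. Let $\Gamma$ be a Cayley graph of $G$ and let $R=H_1(\Gamma)$. Then
\begin{equation}\label{eq:resolution}
0\to R\to C_1(\Gamma)\to C_0(\Gamma)\to\Q\to0
\end{equation}
is a resolution by finitely generated projective $\Q G$-modules. Fix a split injection $\iota\colon R\to(\Q G)^n$.

The next observation is well known; compare \cite{JL25}.

\begin{lem}\label{lem:indicable}
$G$ is locally indicable.
\end{lem}
\begin{proof}
Let $H\ne1$ be a finitely generated subgroup, with von Neumann algebra $\mathcal NH$. Since $R$ is projective and $\mathcal NH\otimes_H\Q G$ embeds in $\ell^2G$, the module $\mathcal NH\otimes_HR$ embeds in $\ell^2G\otimes_GR$. The latter injects into $\ell^2G\otimes_GC_1(\Gamma)$ because $\bb_2(G)=0$. Regarding \eqref{eq:resolution} as a resolution over $H$, we get $\bb_2(H)=0$. As $H$ is torsion-free and word-hyperbolic, it has a finite classifying space, and
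\[
1-b_1(H)+b_2(H)=\chi(H)=-\bb_1(H)\le0.
\]
Hence $b_1(H)\ge1$.
\end{proof}

So \S\ref{sec:series} applies. Since $H_2(G;\D)=0$, the map $\D\otimes_GR\to\D\otimes_GC_1(\Gamma)$ is an injection of $\D$-vector spaces. Therefore $\iota$ extends to a $G$-map $C_1(\Gamma)\to\D^n$. Composing with $a\mapsto\widehat a$, we obtain a $G$-map
\[
B\colon C_1(\Gamma)\to\M^n\qquad\text{with}\qquad B|_R=\iota.
\]
This is the half wall of the introduction. The support of a vector of series will mean the union of the supports of its coordinates.

A \emph{bad pair} $(H,Y)$ consists of a bad subgroup $H$ and a nonempty connected subgraph $Y\subset\Gamma$ that is $H$-invariant and $H$-cocompact. A \emph{subpair} is a bad pair $(H',Y')$ with $H'\le H$ and $Y'\subset Y$. Every bad subgroup of $H$ belongs to a subpair, since it is finitely generated. Put
\[
Z(Y)=\bigcup_{z\in H_1(Y)}\supp\iota(z),\qquad
S(Y)=\{g^{-1}x: g\in Y^0,\ x\in Z(Y)\}.
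\]
As $H$ is finitely presented, $H_1(Y)$ is a finitely generated $\Q H$-module. So $Z(Y)$ is a finite union of cosets $Hx$, and $S(Y)$ is a finite union of sets $g^{-1}Hx$. Neither set grows when we pass to a subpair.

A subset of $G$ is \emph{thin} if it lies in a finite union of cosets of good subgroups. Left and right cosets give the same notion, since conjugates of good subgroups are good.

\begin{lem}\label{lem:thin}
For each $a\in\D$, every bad pair has a subpair $(H',Y')$ such that $\supp\widehat a\cap S(Y')$ is thin.
\end{lem}
\begin{proof}
We argue by transfinite induction on $\kappa(a)$. Finite sets are thin, so we may assume that Lemma~\ref{lem:levels} provides $P$, $\phi$, $u$ and the $a_j$. By Lemma~\ref{lem:partial} we can pass to a subpair $(H,Y)$ such that each $P\cap g^{-1}Hg$ is good or lies in $\ker\phi$.

If $Pu\cap g^{-1}Hx$ contains an element $y$, then it equals $(P\cap g^{-1}Hg)y$. It is therefore either thin or contained in a single level. Consequently there are a thin set $T$ and a finite set $J\subset\Z$ with
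\[
\supp\widehat a\cap S(Y)\ \subset\ T\cup\bigcup_{j\in J}\supp\widehat{a_j}.
\]
Now apply the inductive hypothesis successively to the $a_j$ with $j\in J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
$(1)\Rightarrow(2)$. Suppose that $G$ is bad, so that $(G,\Gamma)$ is a bad pair.

Whenever a group $H$ acts freely on a connected graph $Y$, and $V$ is a $\Q H$-module, we have
\begin{equation}\label{eq:H2}
H^2(H;V)=\operatorname{coker}\big(\Hom_H(C_1(Y),V)\to\Hom_H(H_1(Y),V)\big).
\end{equation}
This is natural in $V$ and compatible with restriction to subgroups and invariant connected subgraphs. Let $\mu\in H^2(G;(\Q G)^n)$ be the class of $\iota$. We will find a bad subgroup on which $\mu$ vanishes.

Let $e_1,\dots,e_d$ be edges at $1$ representing the $G$-orbits of edges of $\Gamma$. Applying Lemma~\ref{lem:thin} to each coordinate of each $B(e_i)$, we obtain a bad pair $(H,Y)$ such that all the sets $\supp B(e_i)\cap S(Y)$ are thin. Choose good subgroups $L_1,\dots,L_k$ such that these sets are covered by finitely many left cosets of the $L_j$, and let $L_0=1$.

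For $0\le j\le k$, let $A_j$ be the space of functions $G\to\Q^n$ that are supported in finitely many left cosets of $L_0,\dots,L_j$. These are $G$-modules under left translation, and
\[
(\Q G)^n=A_0\subset A_1\subset\dots\subset A_k.
\]

For an edge $e$ of $Y$, let $B_Y(e)$ agree with $B(e)$ on $Z(Y)$ and vanish elsewhere. Since $Z(Y)$ is $H$-invariant, $B_Y$ is an $H$-map on $C_1(Y)$. By the definition of $Z(Y)$, it agrees with $\iota$ on $H_1(Y)$. Each edge of $Y$ is of the form $ge_i$ with $g\in Y^0$, and
\[
\supp B_Y(ge_i)=g\big(\supp B(e_i)\cap g^{-1}Z(Y)\big)\subset g\big(\supp B(e_i)\cap S(Y)\big).
\]
So $B_Y$ takes values in $A_k$. By \eqref{eq:H2}, the image of $\mu$ in $H^2(H;A_k)$ is zero.

Suppose that $j\ge1$ and that $\mu$ has zero image in $H^2(H_j;A_j)$ for some bad subgroup $H_j$. Its image in $H^2(H_j;A_{j-1})$ then comes from a class $c\in H^1(H_j;A_j/A_{j-1})$ under the connecting homomorphism. For $\omega\in G/L_j$, let $V_\omega\subset A_j/A_{j-1}$ be the image of the functions supported in $\omega$. These subspaces span $A_j/A_{j-1}$. Their sum is direct, because $A_{j-1}$ is closed under restriction of functions to subsets of $G$. The group $H_j$ permutes the $V_\omega$, and its point stabilizers $H_j\cap gL_jg^{-1}$ in $G/L_j$ are good by (a) and (b). By Proposition~\ref{prop:cocycle}, $c$ vanishes on a bad subgroup $H_{j-1}\le H_j$. Thus $\mu$ has zero image in $H^2(H_{j-1};A_{j-1})$.

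Starting from $H_k=H$, we reach a bad subgroup $H_0$ on which $\mu$ vanishes. Apply \eqref{eq:H2} to the action of $H_0$ on $\Gamma$. It shows that $\iota$ extends to an $H_0$-map $C_1(\Gamma)\to(\Q G)^n$. Since $\iota$ is split, $R$ is a direct summand of $C_1(\Gamma)$ over $\Q H_0$. Hence $C_1(\Gamma)/R$ is projective over $\Q H_0$, and \eqref{eq:resolution} gives $\cd_\Q H_0\le1$. As $H_0$ is torsion-free, it is free by Dunwoody's theorem \cite{Dun79}. But finitely generated free groups are good. This contradiction shows that $G$ is virtually special, and so cubulated.

$(2)\Rightarrow(3)$. Every cubulated locally quasiconvex word-hyperbolic group is virtually free-by-cyclic by \cite{FLS26}. (To obtain $(1)\Rightarrow(3)$, Proposition~\ref{prop:KL} suffices.)

$(3)\Rightarrow(1)$. A free-by-cyclic group has cohomological dimension at most two and vanishing $\bb_2$; see \cite{KL24}. Both properties pass to torsion-free overgroups of finite index.
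\end{proof}

The properties of special groups established in \cite{HW08} now give:

\begin{cor}
A locally quasiconvex word-hyperbolic group with $\cd G\le2$ and $\bb_2(G)=0$ is linear over $\Z$, and each of its finitely generated subgroups is separable.
\end{cor}

For torsion-free word-hyperbolic groups, $\cd G=\dim\partial G+1$ \cite{BM91}, and the vanishing of $\bb_2$ is a quasi-isometry invariant (see \cite{BP03}). Hence:

\begin{cor}
Among torsion-free locally quasiconvex word-hyperbolic groups, being cubulated is a quasi-isometry invariant.
\end{cor}

\section{Cubulating from the Boundary}\label{sec:boundary}
Let $G$ be torsion-free and word-hyperbolic. We assume that $G$ is nonelementary, since otherwise there is nothing to prove. Write $\overline G=G\cup\partial G$, let $|g|$ denote word length, and let $(x|y)$ be the Gromov product at $1$.

Fix $\lambda<1$ close to $1$, and give each edge $e$ of $\Gamma$ the length $\lambda^{d(1,e)}$. The resulting path metric $\rho$ on $G$ has completion $\overline G$, and $\rho(x,y)$ is comparable to $\lambda^{(x|y)}$ for $x\ne y$ \cite[Chapter 11]{CDP90}. In particular $\rho$ restricts to a visual metric on $\partial G$.

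The functions of finite energy form an algebra containing the constants and the finitely supported functions on $G$. In the next three lemmas we assume the hypothesis of Theorem~\ref{thm:boundary}. This algebra then separates the points of $\overline G$, so it is dense in $C(\overline G)$ by the Stone--Weierstrass theorem.

The first lemma is reminiscent of the theorem of Bishop and Jones that finitely generated geometrically infinite Kleinian groups in $\mathbb H^3$ have limit sets of dimension two \cite{BJ97}. Its proof is a count of von Neumann dimensions, for which we refer to \cite{Luc02}.

\begin{lem}\label{lem:lqc}
$G$ is locally quasiconvex.
\end{lem}
\begin{proof}
Choose $c_0>0$ such that $\rho(x,y)\ge c_0$ whenever $x\ne y$ and $(x|y)=0$. By compactness there are functions $f_1,\dots,f_m$ of finite energy such that any $x,y\in\overline G$ with $\rho(x,y)\ge c_0$ satisfy $f_k(x)-f_k(y)>3$ for some $k$. Choose $0<c_1<c_0$ so that $|f_k(x)-f_k(x')|\le1$ for all $k$ whenever $\rho(x,x')\le c_1$. Below, $C$ denotes constants depending only on these data.

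Define a $G$-map
\[
\Phi\colon C_1(\Gamma;\R)\to\ell^2(G\times\{1,\dots,m\}),\qquad
\Phi(\theta)(g,k)=\langle df_k,g^{-1}\theta\rangle.
\]
Its values are square summable because the $f_k$ have finite energy. Note that $\Phi(\theta)$ depends only on $\partial\theta$.

Let $H$ be a finitely generated subgroup. Let $Y\subset\Gamma$ be a connected $H$-cocompact subgraph containing $H$, with $E$ orbits of edges. Let $W$ be the set of vertices lying on geodesics between distinct vertices of $Y$. It suffices to show that $H\backslash W$ is finite.

Let $g\in W$. Then $g^{-1}Y$ contains vertices $x\ne y$ with $(x|y)=0$, and a path from $x$ to $y$. Choose $k$ with $f_k(x)-f_k(y)>3$. For $t\in[0,c_1]$, let $x_t$ be the last vertex of the path with $\rho(x,x_t)\le t$. The next edge of the path has length at most $\lambda^{|x_t|-1}$, so
\[
t-\lambda^{|x_t|-1}\le\rho(x,x_t)\le t.
\]
Fix a geodesic $[1,z]$ for each vertex $z$, and let $\theta^+$ be the average of the $1$-chains $[1,x_t]$ over $t\in[0,c_1]$. This is a finitely supported chain.

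Suppose $[1,x_t]$ contains an edge $e$ whose endpoint $p$ nearer to $1$ has $|p|=j$. Then $|x_t|>j$ and $\rho(p,x_t)\le\lambda^j/(1-\lambda)$, and so $|t-\rho(x,p)|\le C\lambda^j$. Hence the coefficient of $e$ in $\theta^+$ has absolute value at most $C\lambda^j$. Let $\theta_j^+$ be the part of $\theta^+$ carried by the edges at distance $j$ from $1$. Since $\|\theta_j^+\|_1\le1$, we get $\|\theta_j^+\|_2\le C\lambda^{j/2}$.

Word-hyperbolic groups have the rapid decay property \cite{dlH88}: there is a polynomial $q$ such that $\|\alpha*\beta\|_2\le q(r)\|\alpha\|_2\|\beta\|_2$ whenever $\alpha$ is supported in the ball of radius $r$. Write $\theta_j^+=\sum_i\alpha_ie_i$, where the $e_i$ are edges at $1$ representing the orbits and $\alpha_i\in\R G$. Then $\Phi(\theta_j^+)=\sum_i\alpha_i*\Phi(e_i)$, and therefore
\[
\|\Phi(\theta^+)\|_2\le C\sum_{j\ge0}q(j+1)\lambda^{j/2}\le C.
\]

Define $\theta^-$ in the same way with the roles of $x$ and $y$ exchanged, and put $v_g=\Phi(g\theta^+-g\theta^-)$. Then $\|v_g\|_2\le C$, and $v_g(g,k)\ge1$ by the choice of $c_1$. The boundary of $g\theta^+-g\theta^-$ is a difference of two probability measures on $Y^0$. As $Y$ is connected, $v_g$ lies in $\Phi(C_1(Y;\R))$.

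Let $\mathcal V$ be the closed complex span of $\Phi(C_1(Y;\R))$, and let $\Pi$ be the orthogonal projection onto $\mathcal V$. Pairing with $v_g$ shows that $\|\Pi\delta_{(g,k)}\|\ge1/C$. On the other hand, $\mathcal V$ is generated by $E$ vectors as a Hilbert $H$-module. Thus
\[
E\ \ge\ \dim_H\mathcal V\ =\ \sum_{g\in H\backslash G}\ \sum_{k=1}^m\|\Pi\delta_{(g,k)}\|^2\ \ge\ \frac{|H\backslash W|}{C^2}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:dim}
$\cd G\le2$.
\end{lem}
\begin{proof}
By \cite{BM91} it suffices to show that $\dim\partial G\le1$. Otherwise some map $\partial G\to\R^2$ has a stable value \cite[Chapter VI]{HuW41}, and then the images of all sufficiently close maps contain a fixed disc. So it is enough to approximate any map by maps whose images have arbitrarily small area. By density, we may assume that the given map is the restriction of a map $F\colon\overline G\to\R^2$ whose coordinates have finite energy.

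For fixed $j$, the open sets
\[
O_g=\{\xi\in\partial G:\rho(g,\xi)<2\lambda^j/(1-\lambda)\},\qquad|g|=j,
\]
cover $\partial G$. There is an $r$, independent of $j$, such that $O_g\cap O_{g'}\ne\emptyset$ implies $d(g,g')\le r$. Let $(\psi_g)$ be a subordinate partition of unity and put $F_j=\sum_g\psi_gF(g)$. Then $F_j\to F$ uniformly on $\partial G$.

The image of $F_j$ is covered by the discs with centers $F(g)$, $|g|=j$, and radii $\max\{|F(g)-F(g')|:d(g,g')\le r\}$. Their total area is at most a constant times the energy of $F$ on the edges at distance at least $j-r$ from $1$. This tends to zero.
\end{proof}

For conformal dimension less than two, the next lemma is a case of Bourdon's vanishing theorem \cite{Bou16}.

\begin{lem}\label{lem:b2}
$\bb_2(G)=0$.
\end{lem}
\begin{proof}
Let $X$ be a Rips complex with sufficiently large parameter. By \cite{BM91}, the connecting map of the pair $(X\cup\partial G,\partial G)$ is an isomorphism
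\[
\check H^1(\partial G;\Z)\to H^2_c(X;\Z)=H^2(G;\Z G).
\]
Represent a class on the left by a map $\partial G\to S^1\subset\mathbb C$. Extend it to $\overline G\to\mathbb C$, approximate by a function of finite energy, change finitely many values on $G$, and divide by the modulus. This gives $F\colon\overline G\to S^1$ of finite energy whose restriction represents the same class.

For each edge $xy$ of $X$, with a chosen orientation, let $\beta(xy)=\frac1{2\pi}\operatorname{Arg}(F(y)/F(x))$. The cochain $\beta$ is square summable. On all but finitely many simplices the values of $F$ lie in a short arc. So $F$ extends by interpolation to a neighborhood of $\partial G$ in $X\cup\partial G$, and there $\beta$ is the pullback of the normalized angular form. Hence $\delta\beta$ is finitely supported, and it represents over $\R$ the image of our class under the connecting map.

It follows that $H^2(G;\Q G)\to H^2(G;\ell^2G)$ is zero. By Lemma~\ref{lem:dim}, we again have the projective resolution \eqref{eq:resolution} and a split injection $\iota\colon R\to(\Q G)^n$. By \eqref{eq:H2}, $\iota$ extends to a $G$-map $C_1(\Gamma)\to(\ell^2G)^n\subset\mathcal U^n$, where $\mathcal U$ is the algebra of operators affiliated to $\mathcal NG$. The injection $\mathcal U\otimes_GR\to\mathcal U^n$ therefore factors through $\mathcal U\otimes_GC_1(\Gamma)$. So $H_2(G;\mathcal U)=0$, and $\bb_2(G)=0$ by \cite[Chapter 8]{Luc02}.
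\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
By Lemmas~\ref{lem:lqc}, \ref{lem:dim} and~\ref{lem:b2}, the group $G$ is locally quasiconvex and satisfies condition (1) of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:confdim}]
We recall the construction of separating functions from \cite{BP03,BK15}. Let $\varrho$ be an Ahlfors $Q$-regular metric on $\partial G$ that is quasisymmetric to $\rho$, with $Q<2$. Every vertex is uniformly close to a geodesic ray from $1$, so we can choose $\xi_g\in\partial G$ with $\rho(g,\xi_g)\le C\lambda^{|g|}$. Given $u\in\partial G$, set $f(\xi)=\varrho(u,\xi)$ on $\partial G$ and $f(g)=\varrho(u,\xi_g)$ on $G$. Then $f$ is continuous and separates $u$ from every other point of $\partial G$.

Let $D_g\subset\partial G$ be the $\rho$-ball about $\xi_g$ of radius $C'\lambda^{|g|}$, where $C'$ is large enough that $D_g$ contains $\xi_{g'}$ for each neighbor $g'$ of $g$. For fixed $j$, the balls $D_g$ with $|g|=j$ have uniformly bounded overlap. By quasisymmetry, each contains a $\varrho$-ball of radius comparable to $\diam_\varrho D_g$. Ahlfors regularity thus bounds $\sum_{|g|=j}(\diam_\varrho D_g)^Q$ independently of $j$.

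Quasisymmetric maps of uniformly perfect compact spaces are H\"older \cite[Chapter 11]{Hei01}, so $\diam_\varrho D_g$ decays exponentially in $|g|$. As $Q<2$, the sum $\sum_{g\in G}(\diam_\varrho D_g)^2$ converges. Hence $f$ has finite energy, and Theorem~\ref{thm:boundary} applies.
\end{proof}

Let $K$ be a compact locally CAT($-1$) geodesic space. Its \emph{entropy} is the exponential growth rate of an orbit of $\pi_1K$ in the universal cover. The boundary of the universal cover has a visual metric that is Ahlfors regular of dimension equal to the entropy \cite{Bou95,Coo93}. Since $\pi_1K$ is torsion-free, we conclude:

\begin{cor}
The fundamental group of a compact locally CAT($-1$) geodesic space of entropy less than $2$ is virtually special. In particular it is residually finite and linear over $\Z$.
\end{cor}

\begin{rem}[Scope]
Closed hyperbolic $3$-manifold groups have boundaries of conformal dimension $2$, and they are neither locally quasiconvex nor virtually free-by-cyclic. So the strict inequality in Corollary~\ref{cor:confdim} is needed for those two conclusions.

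Theorem~\ref{thm:boundary} and Corollary~\ref{cor:confdim} extend at once to virtually torsion-free groups, but we have not proved them in the presence of arbitrary torsion. Nor have we proved $(1)\Rightarrow(2)$ of Theorem~\ref{thm:main} without local quasiconvexity. That would require a substitute for Lemmas~\ref{lem:kernel} and~\ref{lem:partial} and Proposition~\ref{prop:cocycle} when the subgroups involved are distorted, as well as another source of local indicability.
\end{rem}

\end{document}
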